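\documentclass[10pt,reqno]{amsart}
\usepackage[hmargin=3.2cm,vmargin=3.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\gr}{gr}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\MM}{\overline M}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\IH}{{I\!H}}
\newcommand{\IR}{{I\!R}}
\newcommand{\RH}{{R\hspace{-0.5pt}H}}
\newcommand{\IRH}{{I\!R\hspace{-0.5pt}H}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\V}{\mathbb V}
\newcommand{\VV}{\mathbf V}
\newcommand{\IV}{\mathbf{IV}}
\newcommand{\Mot}{\mathsf{Mot}}
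\newcommand{\Taut}{\mathsf{Taut}}
\newcommand{\real}{\mathsf{real}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\rt}{\mathsf{rt}}
\newcommand{\ct}{\mathsf{ct}}

\title{Tautological classes and the decomposition theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the decomposition theorem and the relative hard Lefschetz theorem hold for the tautological Chow ring of $\MM_{g,n}$, both for the maps that forget markings and for the Torelli map to the Satake compactification. The reason is that tautological correspondences induce every endomorphism of the perverse cohomology sheaves, and that the correspondences inducing zero are nilpotent. We obtain a group of tautological intersection Chow classes for each representation of $\Sp(2h)$. Every ring $R^\bullet(\MM_{g,n})$ is a direct sum of products of these groups, with multiplicities that can be computed on single fibers. This carries out a program proposed by Petersen, Tavakol and Yin, and extends it to the Torelli map, where it has content also for $n=0$. The Gorenstein kernel and the kernel of the cycle class map decompose in the same way.
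\end{abstract}

\maketitle

\section{Introduction}

Fix $g\ge 2$. The tautological ring $R^\bullet(\MM_{g,n})\subseteq\CH^\bullet(\MM_{g,n})$ is spanned by an explicit finite list of classes, and the problem is to find the relations among them. The ring is very large, but much of its size has a simple cause: marked points and rational components can be arranged in many ways. To separate this combinatorics from the geometry of curves of positive genus, one can choose a map $f\colon\MM_{g,n}\to B$ that forgets it, and apply the decomposition theorem \cite{bbd} to $Rf_*\Q$. The cohomology of $\MM_{g,n}$ then becomes a sum of intersection cohomology groups of subvarieties of $B$. The question is whether the tautological ring decomposes along with it.

Over the locus of smooth curves this was settled by Petersen, Tavakol and Yin \cite{pty}. They attach to each dominant weight $\lambda$ of $\Sp(2g)$ a relative Chow motive $\VV_\lambda$ over $M_g$, lifting the local system $\V_\lambda$, and a tautological group $R^\bullet(M_g,\VV_\lambda)$. These groups determine the tautological groups of all powers $C_g^n$ of the universal curve. In their introduction they propose that similar groups should exist inside $\IH^\bullet(\MM_g,\V_\lambda)$, that these should govern all the rings $R^\bullet(\MM_{g,n})$, and that the whole picture should lift to Chow groups.

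Two things stand in the way. The projectors of \cite{pty} come from the Brauer algebra, and there is no such formula once the fibers are singular. Moreover, it would not be enough to know that algebraic projectors exist. An algebraic correspondence has no reason to preserve the tautological ring, which is in general smaller than the Chow ring and does not satisfy Poincar\'e duality.

We deal with both points at once. A correspondence is called \emph{tautological} if it is built from pullbacks and pushforwards along gluing and forgetful maps and from multiplication by tautological classes (Definition \ref{def:taut}). Let $M_g^*$ be the closure of the locus of jacobians in the Satake compactification of $A_g$.

\begin{thm}\label{A}
Let $f\colon\MM_{g,n}\to B$ be a forgetful map to $B=\MM_{g,m}$, or the Torelli map to $B=M_g^*$. Every endomorphism of the graded perverse sheaf $\bigoplus_j\pH^j(Rf_*\Q)$ is induced by a tautological correspondence over $B$. Every correspondence of degree zero over $B$ that induces the zero endomorphism is nilpotent modulo rational equivalence.
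\end{thm}

From this we obtain, for $B=\MM_h$ or $B=M_h^*$, groups $\IR^k(B,\VV_\lambda)$ of \emph{tautological intersection Chow classes}, with cycle class maps to $\IH^{2k-|\lambda|}(B,\V_\lambda)$. The Torelli map gives the finer decomposition, so we state the result for it. A \emph{block} is a finite multiset $\mu=\{(h_1,\lambda^1),\dots,(h_r,\lambda^r)\}$, where $h_i\ge1$ and $\lambda^i$ is a dominant weight of $\Sp(2h_i)$, with $|\lambda^i|$ even if $h_i\le2$. Put $|\mu|=\sum|\lambda^i|$ and $\dim\mu=\sum\dim M_{h_i}^*$. Let $\Aut(\mu)$ be the group that permutes equal pairs.

\begin{thm}\label{B}
To each block $\mu$ there is associated a graded representation $\IR^\bullet(\mu)$ of $\Aut(\mu)$, with an equivariant surjection $\bigotimes_i\IR^\bullet(M_{h_i}^*,\VV_{\lambda^i})\to\IR^\bullet(\mu)$ that becomes an isomorphism modulo homological equivalence. For all $g\ge2$ and $n\ge0$ we have
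\begin{equation}\label{main}
R^k(\MM_{g,n})\cong\bigoplus_{\mu}\ \bigoplus_{i=0}^{e(\mu)}K^i_\mu\otimes_{\Aut(\mu)}\IR^{k-i}(\mu),\qquad e(\mu)=3g-3+n-\dim\mu-|\mu|,
\end{equation}
where $\mu$ runs over the blocks with $\sum h_i\le g$. The $K_\mu^i$ are the multiplicity spaces in the decomposition theorem for $\MM_{g,n}\to M_g^*$, and they satisfy hard Lefschetz: $K_\mu^i\cong K_\mu^{e(\mu)-i}$.
\end{thm}

The groups $\IR^\bullet(\mu)$ do not depend on $g$ or $n$. In addition we prove the following.

\begin{enumerate}[(i)]
\item The group $\IR^\bullet(\MM_g,\VV_\lambda)$ surjects onto $R^\bullet(M_g,\VV_\lambda)$, and it contains $\IR^\bullet(M_g^*,\VV_\lambda)$ as a direct summand. So these groups govern the tautological rings, as proposed in \cite{pty}. There is a parallel statement for curves of compact type.
\item The spaces $K^i_\mu$ are computed by an explicit intersection matrix on one fiber of the Torelli map. No knowledge of tautological relations in positive genus is needed to find them.
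\item The relative hard Lefschetz isomorphisms have tautological inverses. In particular, tautological cohomology satisfies hard Lefschetz with respect to the perverse filtration.
\item The Gorenstein kernel and the kernel of the cycle class map decompose as in \eqref{main}. Both vanish on the blocks in which every $h_i$ equals $1$.
\end{enumerate}

The last point bears on the conjectures that have guided the subject. The Gorenstein conjecture is now known to fail for stable curves \cite{pt,canning}, for curves of compact type \cite{pet2,cls} and for smooth curves \cite{pixton}. There is also a cohomological relation on $\MM_{2,14}$ which is not among Pixton's relations, and which is expected to be nonzero in the Chow ring \cite{ckppps}. Theorem \ref{B} says where the failures of duality and of injectivity can occur, and how often each of them is repeated in every $\MM_{g,n}$. It does not compute the groups $\IR^\bullet(M_h^*,\VV_\lambda)$ for $h\ge2$. In particular we do not decide whether the Faber--Zagier relations on $M_g$ are complete, which is a question about a quotient of the single group $\IR^\bullet(M_g^*,\VV_0)$.

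\subsection{How to read this paper}
Sections \ref{s:mot} and \ref{s:strata} contain preliminaries. The two halves of Theorem \ref{A} are proved independently in Sections \ref{s:nil} and \ref{s:full}. A reader interested only in cohomology can skip Section \ref{s:nil}. Theorem \ref{B} is deduced in Section \ref{s:dec}, and Sections \ref{s:ex} and \ref{s:gor} give examples and consequences. Section \ref{s:rel} discusses earlier work on motivic decompositions.

\subsection{Conventions}
We work over $\mathbf C$, and Chow and cohomology groups have rational coefficients. Moduli spaces are coarse unless we call them stacks. We write $\MM_1$ for $\MM_{1,1}$. The tautological ring $R^\bullet(X)$ of a product $X=\prod\MM_{g_i,n_i}$ is the image of $\bigotimes R^\bullet(\MM_{g_i,n_i})$ in $\CH^\bullet(X)$, and $\RH^\bullet(X)$ is its image in cohomology.

\section{Chow motives over a singular base}\label{s:mot}

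\subsection{The category of Corti and Hanamura}
Let $B$ be a projective variety. We consider morphisms $f\colon X\to B$, where $X$ is the quotient of a connected smooth projective variety by a finite group. Every $\MM_{g,n}$ is such a quotient \cite{bp}. The category $\Mot(B)$ of \cite{ch} is the idempotent completion of the additive category generated by symbols $h(X)(r)$, $r\in\Z$, with
\[
\Hom\big(h(X)(r),h(Y)(s)\big)=\CH_{\dim Y+r-s}(X\times_BY).
\]
(In \cite{ch} the varieties are smooth. The motive of a quotient is the invariant summand of the motive of a smooth cover.) A map $\phi\colon Y\to X$ over $B$ gives morphisms $\phi^*\colon h(X)\to h(Y)$ and $\phi_*\colon h(Y)(\dim Y-\dim X)\to h(X)$. There are additive functors with
\[
\CH^k\big(h(X)(r)\big)=\CH^{k+r}(X),\qquad \real\, h(X)(r)=Rf_*\Q[2r]\in D^b_c(B),
\]
and $\real$ takes the transpose of a correspondence to the Verdier dual map. Motives can be pushed forward along a morphism $B\to B'$, and they have external products. We will use three more standard properties.

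\begin{enumerate}[(M1)]
\item Restriction to an open subset of $B$ is a functor. We say that a morphism is \emph{supported on} a closed subset $Z$ if it restricts to zero on $B\smallsetminus Z$, or equivalently if it is represented by a cycle lying over $Z$. These morphisms form a two-sided ideal.
\item For $\phi\colon Y\to X$ over $B$ and a cycle $c$ on $Y\times_BY$, we have $(\phi\times\phi)_*c=\phi_*\circ c\circ\phi^*$.
\item For varieties mapping onto one irreducible subvariety $Z\subseteq B$, restriction of correspondences to the fibers over a general point $z\in Z$ respects composition. The action of $\gamma_z$ on cohomology is the stalk of $\real(\gamma)$ at $z$.
\end{enumerate}

\subsection{Perverse cohomology}
For a motive $M$ let $\gr M=\bigoplus_j\pH^j(\real\,M)$, a graded perverse sheaf. The decomposition theorem \cite{bbd} says that $\gr M$ is semisimple and that $\real\,M\cong\bigoplus_j\pH^j(\real\,M)[-j]$. For $M=h(X)$ such an isomorphism exists in the derived category of mixed Hodge modules, and $\pH^j$ is pure of weight $j$ \cite{saito}.

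For an irreducible closed subset $Z\subseteq B$, let $P^j_Z(M)$ be the sum of the simple summands of $\pH^j(\real\,M)$ whose support is $Z$. On a dense open subset of $Z$ the complex $P^j_Z(M)[-j]$ is a semisimple local system placed in degree $k=j-\dim Z$. We denote it by $L^k_Z(M)$, and we shrink the open subset whenever convenient. Each $L_Z=\bigoplus_kL_Z^k$ is an additive functor, and
\begin{equation}\label{homgr}
\Hom(\gr M,\gr M')=\bigoplus_Z\Hom(L_ZM,L_ZM').
\end{equation}
If $\gamma\in\End(M)$ and $\gr\gamma=0$, then $\real(\gamma)$ is strictly triangular, and hence nilpotent.

\section{Preliminaries on boundary strata}\label{s:strata}

\subsection{The two bases}
From now on $B$ is one of the following. In each case there is a finite set of \emph{types} $\tau$. A type comes with a product of moduli spaces $\overline S_\tau$, a finite group $G_\tau$ that permutes its factors and markings, and a $G_\tau$-invariant map $\xi_\tau\colon\overline S_\tau\to B$.

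\begin{enumerate}[(a)]
\item $B=\MM_{g,m}$. A type is a stable graph $\tau$, and $\overline S_\tau=\prod_v\MM_{g(v),n(v)}$. The group is $\Aut(\tau)$, and $\xi_\tau$ is the gluing map.
\item $B=M_g^*$, with $g\ge1$. A type is a possibly empty multiset $\tau=\{h_1,\dots,h_r\}$ of positive integers with sum at most $g$, and $\overline S_\tau=\prod_i\MM_{h_i}$. The group permutes equal factors, and $\xi_\tau$ sends a tuple of curves to the product of the jacobians of their normalizations. This is a morphism, and it factors through a finite map $\prod_iM^*_{h_i}\to M_g^*$ \cite{namikawa,fc}.
\end{enumerate}

Let $S_\tau\subseteq\overline S_\tau$ be the locus where all the curves are smooth, let $\mathcal S_\tau$ be the corresponding stack, and let $B_\tau=\xi_\tau(S_\tau)$. The $B_\tau$ are irreducible and form a stratification of $B$. We have $\xi_\tau^{-1}(B_\tau)=S_\tau$, and the fibers of $S_\tau\to B_\tau$ are the orbits of $G_\tau$. In case (b) this follows from the Torelli theorem and the uniqueness of the indecomposable factors of a principally polarized abelian variety. We write $L_\tau$ for $L_{\overline B_\tau}$.

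\begin{defn}
Write $\overline S_\tau=\prod_v\MM_{h_v,m_v}$. A \emph{standard space of type $\tau$} is a product
\[
Y=\prod_v\MM_{h_v,m_v+a_v}\times\prod_j\MM_{0,b_j},\qquad a_v\ge0,\quad b_j\ge3.
\]
It is mapped to $B$ by discarding the second product, forgetting the extra markings, and applying $\xi_\tau$.
\end{defn}

For example, $\MM_{g,n}$ is a standard space, whose type is that of the open stratum of $B$.

\begin{lem}\label{cover}
Let $f\colon X\to B$ be a standard space and let $\tau$ be any type. There are finitely many standard spaces $Y_a$ of type $\tau$, and gluing maps $\iota_a\colon Y_a\to X$ over $B$, whose images cover $f^{-1}(B_\tau)$.
\end{lem}

\begin{proof}
The type of $f(x)$ depends only on the dual graphs of the curves that make up $x$. So $f^{-1}(B_\tau)$ is a union of strata of $X$. Let $Y_a\to X$ be the gluing maps onto their closures. Each $Y_a$ is a product over the vertices of a collection of stable graphs.

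In case (a), the graph $\tau$ is obtained from this collection by discarding the graphs of the factors $\MM_{0,b_j}$, forgetting markings, stabilizing and gluing. Each vertex of $\tau$ comes from one vertex of the collection by forgetting half-edges, and all other vertices have genus zero. In case (b), the entries of $\tau$ are the genera of the vertices of positive genus. In both cases $f\circ\iota_a$ has the required form.
\end{proof}

\subsection{The fibers over the open stratum}
Over $\mathcal S_\tau$, the stack underlying a standard space of type $\tau$ is a smooth projective family. Its fibers are products of spaces $\MM_{0,b}$ and of fibers $F$ of the maps of stacks $\MM_{h,m+a}\to\MM_{h,m}$ over smooth pointed curves $(C,p_1,\dots,p_m)$. The spaces $\MM_{0,b}$ are themselves of this form, with $(h,m)=(0,3)$.

The variety $F$ is the wonderful compactification of the arrangement in $C^a$ formed by the loci where several points coincide with each other or with some $p_i$. For $m=0$ it is the space of Fulton and MacPherson \cite{fm}. By Li's blow-up formula \cite{li}, the Chow motive of $F$ is a direct sum of Tate twists of the motives of the varieties $C^j$.

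\begin{lem}\label{inv}
Let $f\colon W\to B$ be a standard space of type $\tau$, and let $U\subseteq B_\tau$ be dense and open. Every section of $R^kf_*\Q$ over $U$ is the restriction of a tautological class on $W$. Moreover, $R^kf_*\Q|_{B_\tau}$ is the direct image of a sum of local systems $\boxtimes_v\V_{\lambda^v}$ on $\mathcal S_\tau$, with $k-\sum|\lambda^v|$ even and nonnegative.
\end{lem}

\begin{proof}
The map $\mathcal S_\tau\to B_\tau$ is proper and quasi-finite, so its direct image functor is exact. Hence $R^kf_*\Q|_{B_\tau}$ is the direct image of the cohomology local system of the smooth family above. The preimage of $U$ is a dense open substack of the smooth connected stack $\mathcal S_\tau$. So a section over $U$ is a class on one fiber which is invariant under $\pi_1(\mathcal S_\tau)$. The fiber and the group are products, and it suffices to treat one factor $F$.

We claim that $H^\bullet(F)$ is generated as an $H^\bullet(C^a)$-algebra by the boundary divisors. These divisors have simple normal crossings. Each nonempty intersection $F'$ of some of them has an open part of the form $\mathrm{Conf}_j(C\smallsetminus\{p_1,\dots,p_m\})\times\prod M_{0,b}$. The image of $H^\bullet(F')$ in the cohomology of this open part is the lowest weight part, which is the same for all smooth compactifications \cite{deligne}. Using the compactification $C^j\times\prod\mathbf P^{b-3}$ we see that it is the image of $H^\bullet(C^j)$. The kernel of the restriction is spanned by classes pushed forward from the boundary divisors of $F'$. The claim follows by induction on $\dim F'$.

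Thus $H^\bullet(F)$ is an equivariant quotient of a sum of copies of $H^\bullet(C^a)$, shifted by even degrees. The monodromy acts on these through $\Sp(2h,\Z)$, which is Zariski dense in $\Sp(2h)$. This proves the last assertion, and it shows that invariant classes lift to invariant classes. By the first fundamental theorem of invariant theory, the invariants in $H^\bullet(C^a)$ are generated by the diagonals and the point classes of the factors. A diagonal pulls back to a sum of boundary divisors of $F$. The point class of a factor is a multiple of the pullback of $\psi_{m+1}$ from $\MM_{h,m+1}$, which has degree $2h-2+m>0$ on $C$. All these classes are restrictions of tautological classes.
\end{proof}

\subsection{Tautological correspondences}
A \emph{tautological map} between standard spaces is a map over $B$ which is a composite of gluing maps, forgetful maps, projections, and permutations of factors and markings.

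\begin{defn}\label{def:taut}
The \emph{tautological correspondences} are the linear combinations of composites of the following morphisms between twists of motives of standard spaces: $\phi^*$ and $\phi_*$ for a tautological map $\phi$, and multiplication by a tautological class. We let $\Taut(B)$ be the idempotent completion of the additive category that they generate. It is a subcategory of $\Mot(B)$, but in general not a full one.
\end{defn}

Tautological rings are closed under pushforward and pullback along tautological maps \cite[Appendix A]{gp}. Therefore $h(X)(r)\mapsto R^{\bullet+r}(X)$ extends to an additive subfunctor $R^\bullet\subseteq\CH^\bullet$ on $\Taut(B)$. Note also that the transpose of a tautological correspondence is tautological.

\section{A nilpotence theorem}\label{s:nil}

We use the following theorem of Kimura \cite{kimura}: if a Chow motive over $\mathbf C$ is a direct sum of Tate twists of motives of products of curves, then its homologically trivial endomorphisms are nilpotent.

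\begin{thm}\label{nil}
Let $M$ be a finite direct sum of twists of motives of standard spaces. Every $\gamma\in\End_{\Mot(B)}(M)$ with $\gr\gamma=0$ is nilpotent.
\end{thm}

\begin{proof}
Let $X$ be the disjoint union of the standard spaces in question. Choose a closed subset $Z\subseteq B$ which is minimal among those supporting some power of $\gamma$. After replacing $\gamma$ by a power, we may assume that $\gamma$ is supported on $Z$ and that $\real(\gamma)=0$. Suppose that $Z$ is not empty. Let $Z_0$ be an irreducible component of $Z$, and let $B_\tau$ be the stratum containing its generic point.

We first construct a smooth cover of the part of $X$ over $Z_0$. Take a finite \'etale cover of $\mathcal S_\tau$ by a scheme. Let $T$ be the reduced preimage in it of a dense open subset of $Z_0\cap B_\tau$, so small that $T$ is smooth and each of its components dominates $Z_0$. Pull back to $T$ the smooth projective families defined by the spaces $Y_a$ of Lemma \ref{cover}. Then compactify and resolve singularities so that the map to $X$ extends. We obtain a smooth projective variety $Y$, possibly disconnected, and a map $\iota\colon Y\to X$. For general $z\in Z_0$ the map $Y_z\to X_z$ is surjective, and the motive of $Y_z$ is a sum of Tate twists of motives of products of curves.

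Represent $\gamma$ by a cycle lying over $Z$. Each component of this cycle that dominates $Z_0$ is the image of a subvariety of $Y\times_BY$ of the same dimension. By (M2) we can write
\[
\gamma=\delta+\gamma',\qquad \delta=\iota_*\circ c\circ\iota^*,
\]
where $c$ is a cycle on $Y\times_BY$, and $\gamma'$ is supported on a closed subset $Z'\subseteq Z$ that does not contain $Z_0$. Put
\[
u=c\circ\iota^*\circ\gamma\circ\iota_*.
\]
This is an endomorphism of a sum of twists of the motives of the components of $Y$, and $\real(u)=0$. By (M3) its restriction $u_z$ to a general fiber is homologically trivial, hence nilpotent. For very general $z$, the fiber $Y_z$ together with $u_z$ is abstractly isomorphic to the geometric generic fiber together with the restriction of $u$. Rational Chow groups inject under field extensions. So some power $u^m$ vanishes over the generic point of $Z_0$, and is supported on a proper closed subset $Z''\subset Z_0$.

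Modulo the ideal of morphisms supported on $Z'$ we now have
\[
\gamma^{2m+1}\equiv(\delta\gamma)^m\delta=\iota_*\circ u^m\circ c\circ\iota^*.
\]
Thus $\gamma^{2m+1}$ is supported on $Z'\cup Z''$, which contradicts the minimality of $Z$.
\end{proof}

\section{Tautological correspondences and perverse sheaves}\label{s:full}

In this section we show that the functor $\gr$ is full on $\Taut(B)$. The first lemma moves every summand of $\gr h(X)$ to a standard space on which it has full support. The second lemma treats summands with full support.

\begin{lem}\label{supp}
Let $X$ be a standard space. The support of every simple summand of $\gr h(X)$ is the closure of a stratum. For a type $\tau$ and maps $\iota_a\colon Y_a\to X$ as in Lemma \ref{cover}, the functor $L_\tau$ takes
\[
\iota^*\colon h(X)\to\bigoplus_ah(Y_a)\qquad\text{and}\qquad\iota_*\colon\bigoplus_ah(Y_a)(\dim Y_a-\dim X)\to h(X)
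\]
to an injection and a surjection, respectively.
\end{lem}

\begin{proof}
Fix a decomposition of $\real\,h(X)$ in the derived category of mixed Hodge modules, and let $P=P_Z^j(h(X))[-j]$ be a nonzero summand. Let $B_\tau$ be the stratum containing the generic point of $Z$. Put $Y=\coprod Y_a$, with structure map $f_Y$, and put $k=j-\dim Z$.

For general $z\in Z$, the stalk $\mathcal H^k(P)_z$ is a nonzero sub-Hodge structure of $H^k(X_z)$, pure of weight $k$. The map $Y_z\to X_z$ is a surjection of projective varieties. So the kernel of $H^k(X_z)\to H^k(Y_z)$ has weights less than $k$ \cite[III, Proposition 8.2.5]{deligne}. It follows that the map of sheaves
\begin{equation}\label{stalkmap}
\mathcal H^k(P)|_{B_\tau}\longrightarrow R^kf_{Y*}\Q|_{B_\tau}
\end{equation}
induced by $\iota^*$ is injective on the stalk at $z$.

The target of \eqref{stalkmap} is the direct image of a local system on the smooth irreducible stack $\mathcal S_\tau$. It therefore has no nonzero local section supported on a proper closed subvariety of $B_\tau$. The source is supported on $Z$, so $Z=\overline B_\tau$. On a dense open subset of $B_\tau$, the map \eqref{stalkmap} is then $L^k_\tau(\iota^*)$, which is thus injective. The assertion about $\iota_*$ follows by Verdier duality.
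\end{proof}

\begin{lem}\label{open}
Let $Y$ and $Y'$ be standard spaces of type $\tau$. Every morphism of graded local systems $w\colon L_\tau(h(Y))\to L_\tau(h(Y')(r))$ is induced by a tautological correspondence.
\end{lem}

\begin{proof}
For $\sigma\in G_\tau$ we define a standard space $W_\sigma$ of type $\tau$. Its factor at $v$ carries the extra markings of $Y$ at $v$ together with those of $Y'$ at $\sigma(v)$. Its additional genus zero factors are those of $Y$ together with those of $Y'$. There are tautological maps $\phi\colon W_\sigma\to Y$ and $\phi'\colon W_\sigma\to Y'$, lying over the identity of $\overline S_\tau$ and over $\sigma$, respectively. Let $W=\coprod_\sigma W_\sigma$.

Let $U\subseteq B_\tau$ be a smooth dense open subset over which all these spaces are topologically locally trivial, and let $b\in U$. The fibers $Y_b$, $Y'_b$ and $W_b$ are disjoint unions of finite quotients of smooth projective varieties, so they satisfy Poincar\'e duality and have pure cohomology. The map
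\[
(\phi,\phi')\colon W_b\to Y_b\times Y'_b
\]
is surjective. Indeed, any two points of $S_\tau$ over $b$ are of the form $s$ and $\sigma s$. On the level of stacks, the fiber of $W_\sigma$ over $s$ maps birationally onto the product of the fiber of $Y$ over $s$ and the fiber of $Y'$ over $\sigma s$. By the weight argument of the previous proof, $(\phi,\phi')$ is then injective on cohomology and surjective on homology.

The stalk of $L_\tau(h(Y))$ at $b$ is all of $H^\bullet(Y_b)$, and likewise for $Y'$. So $w$ is the same as a monodromy invariant class in $H_\bullet(Y_b\times Y'_b)$. The local systems involved are semisimple, and this class lifts to an invariant class in $H_\bullet(W_b)$. By Lemma \ref{inv} the lift has the form $\alpha|_{W_b}\cap[W_b]$, where $\alpha$ is tautological on each $W_\sigma$. By (M3), the correspondence $\phi'_*\circ(\alpha\cdot{-})\circ\phi^*$, summed over $\sigma$, induces $w$.
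\end{proof}

\begin{thm}\label{full}
For all $M,M'\in\Taut(B)$, the map $\Hom_{\Taut(B)}(M,M')\to\Hom(\gr M,\gr M')$ is surjective.
\end{thm}

\begin{proof}
We may assume that $M=h(X)$ and $M'=h(X')(r)$. By \eqref{homgr} and Lemma \ref{supp}, a morphism $u\colon\gr M\to\gr M'$ is a collection of maps $u_\tau\colon L_\tau M\to L_\tau M'$. Suppose that $u\neq0$, and choose $\tau$ with $u_\tau\ne0$ and $\dim B_\tau$ maximal.

Lemma \ref{supp} gives tautological morphisms $\iota^*\colon M\to N$ and $\iota'_*\colon N'\to M'$, where $N$ and $N'$ are sums of twists of motives of standard spaces of type $\tau$, such that $L_\tau(\iota^*)$ is injective and $L_\tau(\iota'_*)$ is surjective. By semisimplicity both maps split. Hence
\[
u_\tau=L_\tau(\iota'_*)\circ w\circ L_\tau(\iota^*)
\]
for some $w\colon L_\tau N\to L_\tau N'$. By Lemma \ref{open} we have $w=L_\tau(c)$ for a tautological morphism $c$.

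Now subtract $\gr(\iota'_*\circ c\circ\iota^*)$ from $u$. This removes the component $u_\tau$. Since $\gr N$ is supported on $\overline B_\tau$, the only other components that change belong to strata of smaller dimension. After finitely many steps we reach $u=0$.
\end{proof}

Theorems \ref{nil} and \ref{full} together prove Theorem \ref{A}.

\section{The decomposition of the tautological ring}\label{s:dec}

\subsection{Lifting decompositions}

\begin{thm}\label{lift}
The following hold in $\Taut(B)$.
\begin{enumerate}
\item Every direct sum decomposition of $\gr M$ is induced by a decomposition of $M$.
\item A morphism $\gamma$ is an isomorphism if $\gr\gamma$ is.
\item Two objects $M$ and $M'$ are isomorphic if $\gr M\cong\gr M'$.
\end{enumerate}
\end{thm}

\begin{proof}
The homomorphism $\End(M)\to\End(\gr M)$ is surjective by Theorem \ref{full}, and its kernel is a nil ideal by Theorem \ref{nil}. Finite complete systems of orthogonal idempotents lift modulo a nil ideal, which gives (1). For (2), choose $\gamma'$ such that $\gr\gamma'$ is inverse to $\gr\gamma$. Then $\gamma'\gamma$ and $\gamma\gamma'$ are unipotent, hence invertible. Part (3) follows from (2) and Theorem \ref{full}.
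\end{proof}

\begin{cor}\label{HL}
Let $X$ be a standard space of dimension $d$, and let $\eta\in R^1(X)$ be ample. There is a decomposition $h(X)=\bigoplus_jh^j(X)$ in $\Taut(B)$ with $\real\,h^j(X)\cong\pH^j(Rf_*\Q)[-j]$. For each $j\ge0$, the component $h^{d-j}(X)\to h^{d+j}(X)(j)$ of multiplication by $\eta^j$ has a tautological inverse. In particular, $\eta^j$ induces isomorphisms
\[
\mathrm{Gr}^P_{d-j}\RH^k(X)\cong\mathrm{Gr}^P_{d+j}\RH^{k+2j}(X),
\]
where $P$ is the restriction of the perverse filtration of $H^\bullet(X)$.
\end{cor}

\begin{proof}
The decomposition exists by Theorem \ref{lift}(1). The relative hard Lefschetz theorem \cite{bbd} says that the component in question is an isomorphism on $\gr$, so Theorem \ref{lift}(2) applies. The decomposition splits the perverse filtration and preserves $\RH^\bullet(X)$, which gives the last statement.
\end{proof}

\subsection{Intersection motives}
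Let $B=\MM_{h,m}$ or $B=M_h^*$, and let $\lambda$ be a dominant weight of $\Sp(2h)$. If the generic curve has an involution, that is, if $B$ is $\MM_1=M_1^*$, $\MM_2$ or $M_2^*$, we assume that $|\lambda|$ is even. (For odd $|\lambda|$ the direct image of $\V_\lambda$ on the coarse space is then zero.) The local system $\V_\lambda$ descends to a dense open subset of $B$. Let $\IC_\lambda$ be its intersection complex, shifted so that it is generically in degree $|\lambda|$.

The local system $\V_\lambda$ occurs in $H^{|\lambda|}(C^{|\lambda|})$, and $H^\bullet(C^a)$ injects into $H^\bullet(F)$. So $\IC_\lambda$ is a summand of $\real\,h(X)$, where $X$ is the standard space obtained by adding $|\lambda|$ markings. By Theorem \ref{lift} we may make the following definition.

\begin{defn}
Let $\IV_\lambda\in\Taut(B)$ be the summand of $h(X)$ whose realization is $\IC_\lambda$. It is unique up to isomorphism in $\Taut(B)$. We put $\IR^k(B,\VV_\lambda)=R^k(\IV_\lambda)$, and we write $\IRH^{2k-|\lambda|}(B,\V_\lambda)$ for its image in $\IH^{2k-|\lambda|}(B,\V_\lambda)$.
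\end{defn}

Since $\End(\IC_\lambda)=\Q$, the subspace $\IRH^\bullet\subseteq\IH^\bullet$ does not depend on any choices.

Now let $\tau$ be a type for $B$. For each factor $v$ of $\overline S_\tau$, let $B_v$ be that factor in case (a), and the corresponding space $M_h^*$ in case (b). Then $\xi_\tau$ factors through a finite map $\xi\colon\prod B_v\to B$. A product of standard spaces over the $B_v$ is a standard space over $B$, and an external product of tautological correspondences is tautological. So a collection of weights $\mu=(\lambda^v)$ as above defines an object
\[
\IV_\mu=\xi_*\big(\boxtimes_v\IV_{\lambda^v}\big)\in\Taut(B).
\]
Since $\xi$ is finite, its realization is the intersection complex of $\xi_*(\boxtimes_v\V_{\lambda^v})$, generically in degree $|\mu|$. We put $\IR^\bullet(\mu)=R^\bullet(\IV_\mu)$.

\begin{thm}\label{indec}
Every object of $\Taut(B)$ is a finite direct sum of summands of objects $\IV_\mu(-i)$. For the motive of a standard space, only $i\ge0$ occurs.
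\end{thm}

\begin{proof}
By Lemma \ref{supp}, each simple summand of $\gr h(X)$ corresponds to a simple local system that embeds in $L^k_\tau(h(Y))$, for some standard space $Y$ of some type $\tau$. By Lemma \ref{inv}, this local system is a summand of some $\xi_*(\boxtimes_v\V_{\lambda^v})$ with $k=|\mu|+2i$ and $i\ge0$. Now apply Theorem \ref{lift}.
\end{proof}

\subsection{The Torelli map}

\begin{proof}[Proof of Theorem \ref{B}]
Take $B=M_g^*$, so that the collections $\mu$ are the blocks of the introduction. Choose once and for all a space $X$ and a projector $p$ defining $\IV_\lambda$, for each pair $(h,\lambda)$. Then $\IR^\bullet(\mu)$ is the image of $p_1\times\dots\times p_r$ on $R^\bullet(X_1\times\dots\times X_r)$, and $\Aut(\mu)$ acts on $\IV_\mu$ by permuting factors. This description does not involve $g$ or $n$. It exhibits $\IR^\bullet(\mu)$ as a quotient of the tensor product, and by the K\"unneth formula its image in cohomology is the tensor product of the images.

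Over a dense open subset of $B_\tau$, the map $\xi$ is an \'etale Galois cover with group $G_\tau$. The local systems $\boxtimes_i\V_{\lambda^i}$ are absolutely irreducible and pairwise nonisomorphic. By Mackey's formula, different blocks have no simple summand in common, and $\End(\gr\IV_\mu)=\Q[\Aut(\mu)]$. Put
\[
K_\mu^i=\Hom\big(\gr\IV_\mu(-i),\,\gr h(\MM_{g,n})\big).
\]
By Theorem \ref{indec} and semisimplicity, the two sides of
\begin{equation}\label{motivic}
h(\MM_{g,n})\cong\bigoplus_{\mu}\bigoplus_{i\ge0}K_\mu^i\otimes_{\Aut(\mu)}\IV_\mu(-i)
\end{equation}
become isomorphic after applying $\gr$. By Theorem \ref{lift}(3) they are isomorphic in $\Taut(B)$. The object $\IV_\mu(-i)$ has perverse degree $\dim\mu+|\mu|+2i$. So the relative hard Lefschetz theorem gives $K_\mu^i\cong K_\mu^{e(\mu)-i}$, and in particular only $i\le e(\mu)$ occurs. Applying the functor $R^k$ to \eqref{motivic} gives \eqref{main}.
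\end{proof}

\begin{rem}
Lemma \ref{supp} identifies $L_\tau(h(X))$ with the image of $L_\tau(\iota^*\iota_*)$. The correspondence $\iota_b^*\iota_{a*}$ is given by the excess intersection formula for boundary strata \cite[Appendix A]{gp}. Over a general point of $B_\tau$ it acts between the cohomology groups of products of the varieties $F$ of Section \ref{s:strata}, whose cohomology rings are known from the blow-up formula. So each $K^i_\mu$ is computed by linear algebra on a single fiber.
\end{rem}

\subsection{Comparison with the open part}

\begin{prop}\label{compare}
Let $g\ge2$. The group $\IR^\bullet(M_g^*,\VV_\lambda)$ is a direct summand of $\IR^\bullet(\MM_g,\VV_\lambda)$. The restriction to $M_g$ of $\IV_\lambda\in\Taut(\MM_g)$ is the motive $\VV_\lambda$ of \cite{pty}, viewed over the coarse space, and restriction maps $\IR^\bullet(\MM_g,\VV_\lambda)$ onto $R^\bullet(M_g,\VV_\lambda)$.
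\end{prop}

\begin{proof}
A standard space over $\MM_g$ is also a standard space over $M_g^*$. So the Torelli map $t$ gives a functor $t_*\colon\Taut(\MM_g)\to\Taut(M_g^*)$, which does not change $R^\bullet$. Since $t$ is birational, $\real(t_*\IV_\lambda)$ contains $\IC_\lambda$ as a summand. The first claim follows from Theorem \ref{lift}.

Let $n=|\lambda|$. In \cite[Section 5]{pty} the motive $\VV_\lambda$ is cut out of the motive of $C_g^n$ by a projector $e\in R^n(C_g^{2n})$. Let $q\colon M_{g,n}^\rt\to C_g^n$ be the contraction. Then $e'=q^*\circ e\circ q_*$ is a projector with the same image and the same tautological classes. Pull $e$ back to $M^\rt_{g,2n}$ and extend it to a tautological class on $\MM_{g,2n}$. Using the two forgetful maps to $\MM_{g,n}$, we obtain a tautological endomorphism $\epsilon$ of $h(\MM_{g,n})$ that restricts to $e'$.

The algebra $\End(\gr h(\MM_{g,n}))$ is finite dimensional, so by Theorem \ref{nil} the element $\epsilon$ satisfies a polynomial equation over $\Q$. Hence there is a polynomial $\pi$ with $\pi(0)=0$ and $\pi(1)=1$ such that $\pi(\epsilon)$ is a projector. This projector also restricts to $e'$. By Theorem \ref{indec}, its image is the sum of $\IV_\lambda$ and of summands of twists of objects $\IV_\mu$ lying over the boundary. The latter restrict to zero on $M_g$. Since $R^\bullet(\MM_{g,n})\to R^\bullet(M_{g,n}^\rt)$ is surjective, the proposition follows.
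\end{proof}

\begin{rem}
For an open subset $U\subseteq B$, the image of $R^\bullet(M)$ in $\CH^\bullet(M|_U)$ is again an additive functor on $\Taut(B)$. For $U=M_g^*\cap A_g$, the isomorphism \eqref{motivic} thus gives a decomposition of $R^\bullet(M_{g,n}^\ct)$, in which only the blocks with $\sum h_i=g$ survive. For $U=M_g^\ct\subset\MM_g$ and $M=\IV_\lambda$ we get the tautological subgroup of $H^\bullet(M_g^\ct,\V_\lambda)$ asked for in \cite{pty}.
\end{rem}

\section{Examples}\label{s:ex}

\subsection{Example: the universal curve}
Let $f\colon\MM_{g,1}\to\MM_g$, and assume for simplicity that $g\ge3$ is odd. The fibers are connected curves. So $Rf_*\Q$ is the sum of $\Q$, $\Q[-2]$, $\IC_{(1)}$, and summands supported on the divisors over which the fiber is reducible. Over a general point of such a divisor there are two components, which gives one summand of rank one. It is constant, because the components have different genera. Theorem \ref{lift} now gives
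\[
R^k(\MM_{g,1})\cong R^k(\MM_g)\oplus R^{k-1}(\MM_g)\oplus\IR^k(\MM_g,\VV_{(1)})\oplus\bigoplus_{0<i<g/2}R^{k-1}(\MM_{i,1}\times\MM_{g-i,1}).
\]
For $k=1$ the left side has rank $g+2$. The first, second and last terms on the right have ranks $(g+3)/2$, $1$ and $(g-1)/2$. Hence $\IR^1(\MM_g,\VV_{(1)})=0$.

\subsection{Example: genus one}\label{genusone}
For $h=1$ and $\lambda=0$ we have $\IV_0=h(\MM_{1,1})$, so $\IR^\bullet(M_1^*,\VV_0)$ is the Chow ring of a projective line. For even $a>0$, the group $\IH^\bullet(M_1^*,\V_a)$ is concentrated in degree $1$, so it contains no cycle classes. The ring $R^\bullet(\MM_{1,n})$ injects into cohomology \cite{pet1}, and therefore $\IR^\bullet(M_1^*,\VV_a)=0$. It follows that $\IR^\bullet(\mu)=0$ for every block containing a pair $(1,a)$ with $a>0$. These blocks can be omitted from \eqref{main}, and every nonzero algebraic cycle in the corresponding summands of \eqref{motivic} is nontautological.

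\subsection{Example: genus two without markings}
The map $\MM_2\to M_2^*$ is bijective over $A_2$. Its fibers over $A_1$, which has codimension $2$, are irreducible curves, and its fiber over the cusp is a curve. So the map is semismall, and $A_1$ is the only relevant stratum besides the open one. We get $h(\MM_2)\cong\IV_0\oplus h(\MM_{1,1})(-1)$. The ranks of $R^\bullet(\MM_2)$ are $1,2,2,1$ \cite{mumford}, so those of $\IR^\bullet(M_2^*,\VV_0)$ are $1,1,1,1$.

\section{Consequences for Gorenstein conjectures}\label{s:gor}

For a standard space $X$, let $N^\bullet(X)\subseteq R^\bullet(X)$ be the \emph{Gorenstein kernel}, consisting of the classes that pair to zero with all tautological classes. Let $Z^\bullet(X)\subseteq N^\bullet(X)$ be the kernel of the cycle class map. Since transposes of tautological correspondences are tautological, both extend to additive subfunctors of $R^\bullet$ on $\Taut(B)$.

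Put $d=\dim M_h^*$. Poincar\'e duality in intersection cohomology gives a pairing
\begin{equation}\label{pairing}
\IR^k(M_h^*,\VV_\lambda)\otimes\IR^{d+|\lambda|-k}(M_h^*,\VV_\lambda)\to\Q,
\end{equation}
and its kernel is $N^\bullet(\IV_\lambda)$. To see this, let $\IV_\lambda$ be the image of a projector $p$ on $h(X)$. A class in $pR^\bullet(X)$ pairs with $R^\bullet(X)$ through $p^tR^\bullet(X)$. The realization of the image of $p^t$ is an even shift of the Verdier dual of $\IC_\lambda$, and hence of $\IC_\lambda$ itself. By Theorem \ref{lift}, this image is isomorphic in $\Taut(M_h^*)$ to a twist of $\IV_\lambda$. The resulting pairing is a nonzero multiple of \eqref{pairing}, because $\End(\IC_\lambda)=\Q$.

\begin{thm}\label{gor}
The isomorphism \eqref{main} restricts to isomorphisms
\[
N^k(\MM_{g,n})\cong\bigoplus_{\mu,i}K^i_\mu\otimes_{\Aut(\mu)}N^{k-i}(\IV_\mu),\qquad Z^k(\MM_{g,n})\cong\bigoplus_{\mu,i}K^i_\mu\otimes_{\Aut(\mu)}Z^{k-i}(\IV_\mu).
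\]
The quotient of $\IR^\bullet(\mu)$ by $N^\bullet$, or by $Z^\bullet$, is the tensor product of the corresponding quotients of the groups $\IR^\bullet(M^*_{h_i},\VV_{\lambda^i})$. If $N^\bullet(\IV_{\lambda^i})=0$ for all $i$ with $h_i\ge2$, then $N^\bullet(\IV_\mu)=0$, and similarly for $Z^\bullet$.
\end{thm}

\begin{proof}
The first statement follows by applying $N^\bullet$ and $Z^\bullet$ to \eqref{motivic}. The intersection pairing on a product is the tensor product of the pairings on the factors, and so is the cycle class map. This gives the second statement. By Section \ref{genusone}, $N^\bullet$ and $Z^\bullet$ vanish on the factors with $h_i=1$. If $N^\bullet$ vanishes on all factors, then the composite
\[
\bigotimes_i\IR^\bullet(M^*_{h_i},\VV_{\lambda^i})\twoheadrightarrow\IR^\bullet(\mu)\twoheadrightarrow\IR^\bullet(\mu)/N^\bullet(\IV_\mu)
\]
is an isomorphism, so $N^\bullet(\IV_\mu)=0$. The same argument applies to $Z^\bullet$.
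\end{proof}

In cohomology, this reduces the nondegeneracy of the pairing in a given codimension to a bounded number of markings. We say that $\RH^{2k}(X)$ is \emph{detected by the pairing} if $N^k(X)=Z^k(X)$.

\begin{cor}
Fix $g\ge2$ and $c\ge0$. Suppose that $\RH^{2k}(\MM_{h,m})$ is detected by the pairing whenever $2\le h\le g$, $k\le c$ and $m\le2k$. Then so is $\RH^{2c}(\MM_{g,n})$, for every $n$.
\end{cor}

\begin{proof}
By Theorem \ref{gor}, the group $\RH^{2c}(\MM_{g,n})$ is built from tensor products of groups $\IRH^{2k-|\lambda|}(M_h^*,\V_\lambda)$ with $h\le g$ and $k\le c$, and it suffices to treat each of these. Such a group vanishes unless $|\lambda|\le2k$. For $h\ge2$ the motive $\IV_\lambda$ is a summand of $h(\MM_{h,|\lambda|})$, so the hypothesis applies. The case $h=1$ is Section \ref{genusone}.
\end{proof}

For a single weight, duality in cohomology can be read off from the ranks.

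\begin{prop}
We have $\dim\IRH^{d-j}(M_h^*,\V_\lambda)\le\dim\IRH^{d+j}(M_h^*,\V_\lambda)$ for all $j\ge0$. The pairing on $\IRH^\bullet(M_h^*,\V_\lambda)$ is perfect if and only if equality holds for all $j$.
\end{prop}

\begin{proof}
The first Chern class $\ell$ of the Hodge bundle is tautological, and it is pulled back from an ample class on $M_h^*$. So it preserves $\IRH^\bullet$. It satisfies hard Lefschetz and the Hodge--Riemann relations on $\IH^\bullet(M_h^*,\V_\lambda)$ \cite{saito}. Hard Lefschetz gives the inequality, and a perfect pairing forces equality. Conversely, if equality holds, then $\IRH^\bullet$ has a Lefschetz decomposition whose primitive parts are primitive in $\IH^\bullet$. They consist of rational Hodge classes, so the Hodge--Riemann form is definite on each of them. The decomposition is orthogonal, and hence the pairing is perfect.
\end{proof}

\section{Relation to work of Wildeshaus and others}\label{s:rel}

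Corti and Hanamura \cite{ch} conjectured that the decomposition theorem always lifts to relative Chow motives, and deduced this from the conjectures of Grothendieck and Murre. It is known, for example, for semismall maps \cite{dcm1} and for families of compactified jacobians of integral curves with planar singularities \cite{msy}. For $h=1$ the motives $\IV_\lambda$ are a relative form of Scholl's motives for modular forms \cite{scholl}.

The closest earlier work is that of Wildeshaus \cite{wildeshaus}. He uses Kimura's theorem, weight structures and gluing to construct intermediate extensions of Chow motives of abelian type, and to lift the decomposition theorem for such motives. The idea of lifting idempotents along a nil ideal in this setting is his, and Theorem \ref{nil} is a direct proof of the case needed here. These methods produce algebraic projectors, but they do not control the action of the projectors on tautological classes. That is the purpose of Theorem \ref{full}. In its proof, the description of multiplicities by intersection forms on fibers follows de Cataldo and Migliorini \cite{dcm2}, and the passage to the semisimple quotient of an algebra of correspondences follows Chriss and Ginzburg \cite[Chapter 8]{cg}.

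For tautological rings, the decomposition over $M_g$ is due to Petersen, Tavakol and Yin \cite{pty}, and Lemma \ref{inv} rests on the same invariant theory. The decomposition of the tautological cohomology of $M_{2,n}^\ct$ was worked out by Petersen \cite{pet2}. Finally, one should not expect the surjection in Theorem \ref{B} to be injective on Chow groups. As Kong observes \cite{kong}, the Bloch--Beilinson conjecture forces the external square of the class found in \cite{ckppps} to vanish, although the class itself is expected to be nonzero.

\begin{thebibliography}{99}
\bibitem{bbd} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem{bp} M. Boggi and M. Pikaart, \emph{Galois covers of moduli of curves}, Compositio Math. 120 (2000).
\bibitem{canning} S. Canning, \emph{The tautological ring of $\MM_{g,n}$ is rarely Gorenstein}, Geom. Topol. 29 (2025).
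\bibitem{ckppps} S. Canning, B. Kong, R. Pandharipande, D. Petersen, A. Pixton and J. Schmitt, \emph{A new tautological relation on $\MM_{2,14}$ in cohomology}, arXiv:2611.17536.
\bibitem{cls} S. Canning, H. Larson and J. Schmitt, \emph{The Gorenstein property and Pixton's conjecture for compact type moduli}, arXiv:2607.02249.
\bibitem{dcm1} M. de Cataldo and L. Migliorini, \emph{The Chow motive of semismall resolutions}, Math. Res. Lett. 11 (2004).
\bibitem{dcm2} M. de Cataldo and L. Migliorini, \emph{The Hodge theory of algebraic maps}, Ann. Sci. \'Ec. Norm. Sup\'er. 38 (2005).
\bibitem{cg} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.
\bibitem{ch} A. Corti and M. Hanamura, \emph{Motivic decomposition and intersection Chow groups I}, Duke Math. J. 103 (2000).
\bibitem{deligne} P. Deligne, \emph{Th\'eorie de Hodge II, III}, Publ. Math. IH\'ES 40 (1971) and 44 (1974).
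\bibitem{fc} G. Faltings and C.-L. Chai, \emph{Degeneration of abelian varieties}, Springer, 1990.
\bibitem{fm} W. Fulton and R. MacPherson, \emph{A compactification of configuration spaces}, Ann. of Math. 139 (1994).
\bibitem{gp} T. Graber and R. Pandharipande, \emph{Constructions of nontautological classes on moduli spaces of curves}, Michigan Math. J. 51 (2003).
\bibitem{kimura} S.-I. Kimura, \emph{Chow groups are finite dimensional, in some sense}, Math. Ann. 331 (2005).
\bibitem{kong} B. Kong, \emph{A candidate for a new tautological relation on $\MM_{4,27}$ in Chow}, arXiv:2612.25496.
\bibitem{li} L. Li, \emph{Chow motive of Fulton--MacPherson configuration spaces and wonderful compactifications}, Michigan Math. J. 58 (2009).
\bibitem{msy} D. Maulik, J. Shen and Q. Yin, \emph{Perverse filtrations and Fourier transforms}, Acta Math. 234 (2025).
\bibitem{mumford} D. Mumford, \emph{Towards an enumerative geometry of the moduli space of curves}, in Arithmetic and geometry II, Birkh\"auser, 1983.
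\bibitem{namikawa} Y. Namikawa, \emph{On the canonical holomorphic map from the moduli space of stable curves to the Igusa monoidal transform}, Nagoya Math. J. 52 (1973).
\bibitem{pet1} D. Petersen, \emph{The structure of the tautological ring in genus one}, Duke Math. J. 163 (2014).
\bibitem{pet2} D. Petersen, \emph{Tautological rings of spaces of pointed genus two curves of compact type}, Compositio Math. 152 (2016).
\bibitem{pty} D. Petersen, M. Tavakol and Q. Yin, \emph{Tautological classes with twisted coefficients}, arXiv:1705.08875.
\bibitem{pt} D. Petersen and O. Tommasi, \emph{The Gorenstein conjecture fails for the tautological ring of $\MM_{2,n}$}, Invent. Math. 196 (2014).
\bibitem{pixton} A. Pixton, \emph{The tautological ring of $M_{25}$ is not Gorenstein}, arXiv:2609.15949.
\bibitem{saito} M. Saito, \emph{Modules de Hodge polarisables} and \emph{Mixed Hodge modules}, Publ. RIMS 24 (1988) and 26 (1990).
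\bibitem{scholl} A. Scholl, \emph{Motives for modular forms}, Invent. Math. 100 (1990).
\bibitem{wildeshaus} J. Wildeshaus, \emph{Intermediate extension of Chow motives of Abelian type}, Adv. Math. 305 (2017).
\end{thebibliography}

\end{document}
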